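\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.25in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CU}{\mathcal{U}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{subsection}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[$p$-adic monodromy of hypersurfaces in all slopes]{$p$-adic monodromy of hypersurfaces in all slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

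\begin{document}

\begin{abstract}
The graded pieces of the slope filtration on the crystalline cohomology of ordinary hypersurfaces form $\Z_p$-local systems, and their trivializations form an Igusa tower. We prove that this tower is irreducible up to abelian characters, for hypersurfaces of dimension $n$ in any fixed characteristic $p\geq n+4$ and of any sufficiently large degree prime to $p$. That is, the monodromy group contains the product of a special linear group for each slope below $n/2$ and, when $n$ is even, the spinor kernel of an orthogonal group for the middle slope.

The proof rests on a model for all the graded pieces modulo $p$ that extends across toric degenerations. It lets us cover the Newton simplex by small simplices of size $p-1$, on which the Fermat hypersurface is ordinary, and assemble their monodromy by means of duality for Stanley--Reisner rings.
\end{abstract}

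\maketitle

\section{Introduction}

Monodromy groups govern the variation of zeta functions in a family of varieties over a finite field. For the universal family of smooth hypersurfaces and $\ell$-adic coefficients, with $\ell$ different from the characteristic, they are well understood. P.\ Deligne found their Zariski closures \cite{De}, and A.\ Beauville determined the underlying integral groups \cite{Be}.

The theory at $\ell=p$ began with J.\ Igusa's theorem that the \'etale part of the $p$-divisible group of the universal ordinary elliptic curve has monodromy $\Z_p^\times$ \cite{Ig}. G.\ Faltings and C.-L.\ Chai extended it to principally polarized abelian varieties \cite{FC}, T.\ Ekedahl to curves \cite{Ek}, and H.\ Hida to Shimura varieties \cite{Hi}. There are also versions for $p$-rank strata of curves, due to J.\ Achter and R.\ Pries \cite{AP}, and for deformation spaces of Barsotti--Tate groups, due to Y.\ Tian \cite{Ti}. Each of these theorems says that a tower of covers of the ordinary locus (or of a stratum) is as irreducible as it can be, and each concerns cohomology in degree one.

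The same problem presents itself for hypersurfaces of any dimension $n$. By a theorem of L.\ Illusie \cite{Il}, the general one is ordinary. Its primitive cohomology has slopes among $0,1,\ldots,n$, and the piece of slope $j$ varies in a $\Z_p$-local system $\Lambda_j$. One would like to know:
\begin{enumerate}
\item whether each $\Lambda_j$ remains irreducible modulo $p$;\label{q1}
\item whether its monodromy is as large as Poincar\'e duality allows;\label{q2}
\item whether the different slopes vary independently, apart from duality.\label{q3}
\end{enumerate}
The corresponding questions about Zariski closures are addressed by M.\ D'Addezio's proof of Crew's parabolicity conjecture \cite{DA}, but Zariski closures say nothing about the reduction modulo a given $p$. We know of no result in the literature on \eqref{q1}--\eqref{q3} that covers the slopes $0<j<n$ for hypersurfaces of large degree.

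In the present paper, we answer all three questions when $p\geq n+4$ is fixed and the degree is large and prime to $p$. For \eqref{q2} and \eqref{q3}, the answer is given up to abelian characters.

\subsection{Main results and outline}

Section \ref{prelim} defines the Igusa tower and states the results that we quote. In Section \ref{model}, we build a model for the local systems $\Lambda_j/p$ that extends across toric degenerations. Section \ref{small} studies degrees less than $p$, and Section \ref{irred} passes to larger degrees.

\begin{thm}[Restatement of Theorem \ref{thm-irr}]
Let $n\geq1$, $p\geq n+4$ and $d\geq p-1$, with $p\nmid d$. For ordinary hypersurfaces of dimension $n$ and degree $d$ over $\overline{\F}_p$, every $\Lambda_j/p$ is absolutely irreducible.
\end{thm}

In Section \ref{big}, we identify the monodromy group.

\begin{thm}[Restatement of Theorem \ref{thm-main}]
Let $n\geq 1$ and $p\geq n+4$. There is an integer $d_0(n,p)$ such that, for all $d\geq d_0(n,p)$ prime to $p$, the geometric monodromy group of $\bigoplus_{j\leq n/2}\Lambda_j$ contains
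\[
\prod_{j<n/2}\SL(\Lambda_j)\times\Omega(\Lambda_{n/2}),
\]
where the last factor is omitted if $n$ is odd.
\end{thm}

Consequences for zeta functions appear in Corollary \ref{cor-app}. We do not treat $p\leq n+3$ or $p\mid d$, and we do not compute the image of the monodromy group under the determinants and the spinor norm. Theorem \ref{thm-main} depends on the classification of finite simple groups through \cite{GS}, while Theorem \ref{thm-irr} does not.

\subsection{Difficulties particular to the intermediate slopes}

In slope $0$, the local system is \'etale cohomology. It is computed by the Hasse--Witt matrix, and it makes sense for singular hypersurfaces. For the other slopes we need a substitute, which we obtain by reducing B.\ Dwork's complex \cite{Dw, AS} modulo $p$. The construction is related to the Cartier isomorphism for twisted de Rham complexes \cite{OV} and to the higher Hasse--Witt matrices of \cite{BV}. Its triangular shape under a subdivision of the Newton polytope is the mechanism of D.\ Wan's decomposition theorems \cite{Wa}. The role of the ideal of interior monomials comes from V.\ Batyrev \cite{Ba} and R.\ Stanley \cite{St}, and the use of overlapping degenerations follows \cite{Ek}.

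A second difficulty is that the small pieces into which a curve degenerates are again curves with known monodromy, whereas hypersurfaces offer no such starting point. We use the degree $p-1$. Here the Fermat hypersurface is ordinary, and its cohomology splits into distinct characters defined over $\F_p$. The hypothesis $p\geq n+4$ ensures that two neighboring simplices of size $p-1$ share an interior lattice point.

\section{Preliminaries}\label{prelim}

\subsection{Notation and conventions}

Let $p$ be an odd prime and $k=\overline{\F}_p$. Monodromy groups are geometric unless we say otherwise. A \emph{constituent} of a representation over $\F_p$ is a composition factor of its extension of scalars to $k$. Brackets denote classes in the Grothendieck group. A \emph{section} of a group is a quotient of a subgroup.

We put $N=n+1$ and $\Sigma=\{0,\ldots,N\}$, and we use variables $x_r$ for $r\in\Sigma$. \textbf{The degree $d$ is always prime to $p$.}

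\subsection{The Igusa tower}\label{tower}

Let $\CU$ be the open subset of the projective space of forms of degree $d$ where the hypersurface is smooth and its Newton and Hodge polygons agree. It is nonempty by \cite{Il}. Since $p\nmid d$, the primitive crystalline cohomology is an $F$-crystal on $\CU$ with a perfect pairing. By \cite[Theorem 2.4.2]{Ka2}, it has a filtration whose graded pieces are Tate twists of unit-root $F$-crystals. These correspond to $\Z_p$-local systems $\Lambda_0,\ldots,\Lambda_n$, defined over $\F_p$ and equivariant for $\GL_{N+1}$.

At an $\F_q$-point, the eigenvalues of geometric Frobenius on $\Lambda_j$ are the numbers $\alpha/q^j$, where $\alpha$ runs over the eigenvalues of slope $j$ on primitive cohomology. The rank $h_j$ of $\Lambda_j$ is the dimension of the Jacobian ring in degree $(j+1)d-N-1$. Cup product identifies $\Lambda_{n-j}$ with $\Lambda_j^\vee$. For $n=0$, the local system $\Lambda_0$ is the standard representation of the symmetric group $S_d$.

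\begin{defi}
The \emph{Igusa tower} $\Ig\to\CU$ classifies isomorphisms of the $\Lambda_j$ with their stalks at a fixed base point, compatible with the pairings. It is a pro-\'etale torsor under
\[
L=\prod_{j<n/2}\GL(\Lambda_j)\times \mathrm{O}(\Lambda_{n/2}).
\]
We write $G\subseteq L$ for its monodromy group, and $L^+=\prod_{j<n/2}\SL(\Lambda_j)\times\Omega(\Lambda_{n/2})$. Here $\Omega$ is the image of the $\Z_p$-points of the spin group, and the last factors are omitted for $n$ odd.
\end{defi}

Let $I\subseteq\Sigma$ with $|I|\geq 2$, and let $1\leq i\leq |I|-1$. We write $P^i(I)$ for the semisimplification of $(\Lambda_{i-1}/p)^\vee$, formed for the restriction of the universal form to the variables indexed by $I$. Thus $P^i(I)^\vee\cong P^{|I|-i}(I)$. We let $P^0(\emptyset)$ be the trivial representation, and we put $P^i(I)=0$ in all other cases.

\subsection{Results that we quote}

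\begin{thm}[\cite{Ek}; see also \cite{AP}]\label{ekedahl}
For the generic pointed curve $C$ of genus $g\geq 3$ over $k$, the monodromy group of $H^1(C,\F_p)$ is $\GL_g(\F_p)$.
\end{thm}

\begin{thm}[{\cite[Theorem 7.1]{GS}}]\label{gs}
Let $H\subseteq\GL_h(k)$, with $h>10$, be a finite group that is irreducible, primitive and tensor-indecomposable. Suppose $H$ contains a non-scalar element $\gamma$ such that $\gamma-1$ has rank at most $\sqrt h/2$. Then either $H$ has a normal quasisimple classical subgroup for which $k^h$ is the natural module, or $H$ modulo scalars is an alternating or symmetric group of degree $h+1$ or $h+2$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.3]{Va}}]\label{vasiu}
Let $p\geq5$, and let $\mathbf H$ be a simply connected semisimple group scheme over $\Z_p$. A closed subgroup of $\mathbf H(\Z_p)$ that surjects onto $\mathbf H(\F_p)$ is all of $\mathbf H(\Z_p)$.
\end{thm}

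\begin{thm}[Hochster; {\cite[Section 5.7]{BH}}]\label{hochster}
The Stanley--Reisner ring of a triangulated ball is Cohen--Macaulay, and its canonical module is the ideal generated by the interior faces.
\end{thm}

\section{A model for the slope filtration modulo $p$}\label{model}

\subsection{Construction}\label{construction}

Let $M$ be the monoid of $m\in\N^\Sigma$ whose \emph{weight} $w(m)=\frac1d\sum_r m_r$ is an integer. The elements of weight one are the lattice points of a simplex $\Delta$. Let $\CL$ be a finite set of linear forms that take integer values on $M$. Take variables $c_a$ for the lattice points $a\in\Delta$ and $t_\ell$ for $\ell\in\CL$, and put $\CO=k[c,t]$. The monomials
\[
X^m=x^m\prod_{\ell\in\CL}t_\ell^{\max(0,\ell(m))},\qquad m\in M,
\]
form a basis of an $\CO$-algebra $R$, graded by weight. The product $X^mX^{m'}$ is $X^{m+m'}$ times a monomial in $t$, and $t_\ell$ divides this monomial exactly when $\ell(m)\ell(m')<0$. We put
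\[
f=\sum_a c_aX^a,\qquad \partial_r=x_r\frac{\partial}{\partial x_r},\qquad \theta_r=\partial_rf,\qquad D_r=\partial_r+\theta_r .
\]
Where all the $t_\ell$ are invertible, these data are pulled back from the case $\CL=\emptyset$, which is the universal form of degree $d$, by a rescaling of the coefficients.

Let $R^{(p)}\subseteq R$ be the span of the monomials $X^{pm}=(X^m)^p$, graded by $w(m)$. Let $\psi\colon R\to R^{(p)}$ be the projection that kills all other monomials. It is $R^{(p)}$-linear, and $\psi\partial_r=0$. Let $\mathrm{AH}$ denote the Artin--Hasse series modulo $p$, and define an $\CO$-linear map from $R$ to the completion of $R^{(p)}$ by
\[
\CC(\xi)=\psi(E\xi),\qquad E=\prod_a\mathrm{AH}(c_aX^a).
\]
Since $\partial_rE=E\sum_{l\geq0}\theta_r^{p^l}$, the equation $\psi\partial_r(E\xi)=0$ reads
\begin{equation}\label{commute}
\CC(D_r\xi)=-\bigl(\theta_r^p+\theta_r^{p^2}+\cdots\bigr)\,\CC(\xi).
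\end{equation}

\begin{defi}
A point of $\operatorname{Spec}\CO$ is \emph{admissible} if the truncation $R_{\leq i}\to R^{(p)}_{\leq i}$ of $\CC$ is bijective there for all $i\leq N+1$. For $\CH\subseteq\CL$, the \emph{stratum} $S_\CH$ is the locus of admissible points at which $t_\ell=0$ for all $\ell\in\CH$.
\end{defi}

Each stratum is open in an affine space. Let $i\leq N+1$. Over the admissible locus, each $\xi\in R_i$ has a unique lift $\tilde\xi\in\xi+R_{<i}$ such that $\CC(\tilde\xi)$ has no terms of weight less than $i$. Let $\Phi_i(\xi)$ be $(-1)^i$ times the term of weight $i$ in $\CC(\tilde\xi)$. Then $\Phi_i\colon R_i\to R_i^{(p)}$ is an isomorphism; up to sign, it is a Schur complement in the matrix of $\CC$. By \eqref{commute}, the lift of $\theta_r\xi$ is $D_r\tilde\xi$, and so
\begin{equation}\label{theta}
\Phi_{i+1}(\theta_r\xi)=\theta_r^p\,\Phi_i(\xi).
\end{equation}

Call an ideal of $R$ over a stratum \emph{stable} if it is spanned by monomials and contains $X^m$ whenever it contains $X^{pm}$. Such an ideal is preserved by $\CC$ and the $D_r$. The truncations of $\CC$ are then block triangular, so the construction of $\Phi_i$ applies to any quotient $Q=J/J'$ of stable ideals. By \cite[Proposition 4.1.1]{Ka1}, the solutions of $\Phi_i(\xi)=\xi^p$ in $Q_i$ form an $\F_p$-local system $W^i(Q)$, whose tensor product with the structure sheaf is $Q_i$. In view of \eqref{theta}, we may define
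\[
V^i(Q)=W^i(Q)\Big/\sum_r\theta_rW^{i-1}(Q).
\]
The tensor product of this local system with the structure sheaf is $(Q/\theta Q)_i$. For $A\subseteq\Sigma$, let $J_A$ be the stable ideal spanned by the $X^m$ with $m_r>0$ for all $r\in A$. We write $V^i_A=V^i(J_A)$ and $V^i=V^i_\emptyset=V^i(R)$.

\subsection{Admissible points}

Let $\CL_0$ be the set of forms $m_r+\cdots+m_s-b\,w(m)$, with $0\leq r\leq s\leq N$ and $0<b<d$. Their zero sets cut $\Delta$ into the Freudenthal triangulation, which is unimodular. For $\CL=\CL_0$, let $o$ be the point at which all $t_\ell=0$ and all $c_a=1$. The fiber $R_o$ is the Stanley--Reisner ring of this triangulation.

\begin{lem}\label{adm}
\begin{enumerate}
\item Let $\CL=\emptyset$ and $d\mid p-1$. Then every form $\sum_r c_rx_r^d$ with all $c_r\neq0$ is admissible. If $a\in M$ has weight $i$ and all $a_r<d$, then $\Phi_i(x^a)$ is a nonzero constant times $\prod_r c_r^{a_r(p-1)/d}\,x^{pa}$.
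\item For every $d$, the point $o$ is admissible. In particular, so is the generic form.
\end{enumerate}
\end{lem}

\begin{proof}
(1) All exponents in $Ex^a$ are congruent to $a$ modulo $d$, and $p\equiv1\bmod d$. Since $\mathrm{AH}$ agrees with the exponential series in degrees less than $p$, the lowest term of $\CC(x^a)$ is the stated one. For $l\in\N^\Sigma$, the highest term of $D^lx^a$ is a unit times $x^{a+dl}$. By \eqref{commute}, the lowest term of $\CC(D^lx^a)$ is a unit times $x^{p(a+dl)}$. So all truncations of $\CC$ are triangular and invertible in the basis $D^lx^a$.

(2) The ring $R_o$ has a filtration by stable ideals in which each quotient is spanned by the monomials in the open cone over one simplex. That quotient is a stable ideal in the ring of the closed simplex. By unimodularity, the closed simplex is the case $d=1$ of (1).
\end{proof}

\subsection{Comparison with crystalline cohomology}

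\begin{prop}\label{compare}
Let $\CL=\emptyset$, $A\subseteq\Sigma$ and $i\leq N+1$. Over a dense open subset of the space of forms,
\[
[V^i_A]=\sum_{I\subseteq\Sigma}\bigl[P^{\,i-|A\smallsetminus I|}(I)\bigr].
\]
\end{prop}

\begin{proof}
Write $W(Q)=\sum_i[W^i(Q)]z^i$ and $P(I)=\sum_i[P^i(I)]z^i$, and work modulo $z^{N+2}$. We first show that
\begin{equation}\label{trace}
(1-z)^{N+1}W(R)=\sum_{I\subseteq\Sigma}P(I).
\end{equation}
All the local systems are defined over $\F_p$. By the Chebotarev and Brauer--Nesbitt theorems, it suffices to compare characteristic polynomials of Frobenius at an admissible form $f$ over $\F_q$ whose coordinate sections $Y_I$ are smooth and ordinary.

View $f$ as a function on the torus whose character group is generated by $M$. The sum of a nontrivial additive character of $f$ over its $\F_q$-points is $q\,\#Y^*(\F_q)-(q-1)^N$, where $Y^*$ is the part of the hypersurface on which no coordinate vanishes. By Dwork's trace formula \cite{Dw}, \cite[Section 2]{AS}, this sum is also $(q-1)^{N+1}\operatorname{Tr}(\alpha)$. Here $\alpha$ is the product of the Frobenius conjugates of the matrix $\Theta B$, where
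\[
\Theta=\operatorname{diag}\bigl(\varpi^{w(m)}\bigr),\qquad B=\bigl(\hat E_{pm-m'}\bigr)_{m,m'\in M}.
\]
In these formulas $\hat E$ is the lift of $E$ formed with the Teichm\"uller lifts of the $c_a$, and $\varpi=\pi^{p-1}$ for a zero $\pi$ of $\sum_l y^{p^l}/p^l$ of valuation $1/(p-1)$. Note that $-\varpi/p\equiv1\bmod\pi$. Inclusion--exclusion over the coordinate sections now gives, for all $\nu\geq1$,
\begin{equation}\label{count}
(1-q^\nu)^{N+1}\operatorname{Tr}(\alpha^\nu)=1+q^\nu\sum_{|I|\geq2}\operatorname{Tr}\bigl(\mathrm{Frob}^\nu\mid H_{\mathrm{prim}}(Y_I)\bigr).
\end{equation}

Divide the matrices into blocks by weight, with all weights above $N+1$ in a single block. Since $B$ reduces to the matrix of $\CC$, admissibility gives a block upper unitriangular $U$ with $BU$ block lower triangular. Semilinear conjugation by $U$ replaces $B$ with $(\Theta^{-1}U^{\sigma}\Theta)^{-1}BU$, where $\sigma$ is Frobenius. If $U\equiv1\bmod\varpi^l$, with $l\geq0$, then the first factor is $\equiv1\bmod\varpi^{l+1}$. Iterating, we make $B$ block lower triangular, and its $i$th diagonal block reduces to $(-1)^i\Phi_i$.

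So the eigenvalues of $\alpha$ of slope less than $N+2$ have integer slopes. Those of slope $i$, divided by $q^i$, reduce to the eigenvalues of the product of the Frobenius conjugates of $\Phi_i$. This product is the action of arithmetic Frobenius on $W^i(R)$. Sorting the eigenvalues in \eqref{count} by slope therefore gives \eqref{trace}.

Now apply \eqref{trace} to the coordinate sections obtained by setting $x_r=0$ for $r$ in a subset $A'\subseteq A$. Inclusion--exclusion gives
\[
(1-z)^{N+1}W(J_A)=\sum_{A'\subseteq A}(z-1)^{|A'|}\sum_{I\cap A'=\emptyset}P(I)=\sum_Iz^{|A\smallsetminus I|}P(I).
\]
As $p\nmid d$ and the $Y_I$ are smooth, the $\theta_r$ form a regular sequence in the polynomial ring. They are therefore regular on the principal ideal generated by $\prod_{r\in A}x_r$, and on its summand $J_A$. By the Koszul resolution, the left side is $\sum_i[V_A^i]z^i$.
\end{proof}

\subsection{Faces and strata}\label{faces}

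Take $\CL=\CL_0$. Every stratum contains $o$, and we put $\Pi_\CH=\pi_1(S_\CH,o)$. For $b\in\N^\Sigma$ and $\emptyset\neq I\subseteq\Sigma$, consider the simplex
\[
F(b,I)=\{m\in\Delta\mid m_r\geq b_r\text{ for }r\in I,\ m_r=b_r\text{ for }r\notin I\}.
\]
Its \emph{size} is $d'=d-\sum_r b_r$, which we require to be positive and prime to $p$.

Suppose that $F=F(b,I)$ is a face of the subdivision of $\Delta$ cut out by $\CH$. Over $S_\CH$, the monomials outside the cone over $F$ span a stable ideal, and we denote the quotient by $R_F$. The substitution $m\mapsto m-w(m)b$ identifies $R_F$ with a ring of the kind constructed in Section \ref{construction}, for forms of degree $d'$ in the variables indexed by $I$. It preserves the span of the $\theta_r$, because $p\nmid dd'$. We thus obtain representations $V^i_A(F)$, for $A\subseteq I$, and $V^i(F)$ of $\Pi_\CH$.

On a dense open subset of $S_\CH$, these are pulled back from the space of forms of degree $d'$, by a smooth map with geometrically irreducible generic fiber. Such a pullback does not change monodromy groups. So Proposition \ref{compare} applies: the constituents of $V_A^i(F)$ are those of the representations $P^{i-|A\smallsetminus I'|}(F')$ attached to the faces $F'=F(b,I')$ of $F$, together with one trivial constituent if $i=|A|$.

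Let $u$ be a lattice point of $\Delta$. Let $S_\CH^u$ be the image of $S_\CH$ under the projection that forgets $c_u$, and let $K_u$ be the kernel of $\Pi_\CH\to\pi_1(S^u_\CH)$. The projection has connected fibers and Zariski-local sections. Hence a representation is trivial on $K_u$ exactly when it is trivial on the geometric generic fiber of the projection.

\begin{defi}
An irreducible representation of $\Pi_\CH$ \emph{involves} $u$ if $K_u$ acts nontrivially on it.
\end{defi}

\begin{rmk}\label{involve}
If $u\notin F$, then $R_F$ and its operators do not depend on $c_u$, so no constituent of $P^i(F)$ involves $u$. For $\CH\subseteq\CH'$, the map $\Pi_{\CH'}\to\Pi_\CH$ takes $K_u$ into $K_u$. So if a representation of $\Pi_\CH$ has no constituent involving $u$, then neither does its restriction to $\Pi_{\CH'}$.
\end{rmk}

\begin{lem}\label{finer}
Let $F'\subseteq F$ be simplices as above that are faces for $\CH'\supseteq\CH$, respectively. Let $u\in F'$ be a lattice point in the relative interior of $F$. Then every constituent of $P^i(F')$ that involves $u$ is a constituent of the restriction of $P^i(F)$ to $\Pi_{\CH'}$.
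\end{lem}

\begin{proof}
The map $V^i(F)\to V^i(F')$ is surjective and $\Pi_{\CH'}$-equivariant. So the given constituent occurs in the restriction of $P^i(F'')$ for some face $F''$ of $F$. By Remark \ref{involve}, we have $u\in F''$, and hence $F''=F$.
\end{proof}

\section{Hypersurfaces of degree less than $p$}\label{small}

From now on, $e=p-1$.

\subsection{Degree $p-1$}

\begin{prop}\label{fermat}
Let $d=e$. The nonzero representations $P^i(I)$ are absolutely irreducible and pairwise non-isomorphic. In particular, only $P^0(\emptyset)$ is trivial, and a nonzero $P^i(I)$ is self-dual only if $2i=|I|$.
\end{prop}

\begin{proof}
For $a\in(\Z/e)^\Sigma$, let $\chi_a$ be the Kummer character of $\prod_rc_r^{a_r}$ on the torus of forms $\sum_r c_rx_r^e$. These characters are distinct and take values in $\F_p^\times$. By Lemma \ref{adm}, the restriction of $V^i$ to the torus is the sum of the $\chi_a$ with $0\leq a_r<e$ and $\sum_ra_r=ie$. By Proposition \ref{compare} and induction on $|I|$, the part $P^i(I)$ receives those $a$ whose support is $I$. This proves that the $P^i(I)$ are pairwise non-isomorphic. Since the characters have multiplicity one, irreducibility over $\F_p$ will imply absolute irreducibility.

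We may take $I=\Sigma$. Any two of the relevant vectors $a$ are joined by a sequence of moves that change just two coordinates and keep their sum. So it suffices to show that, for fixed $a_2,\ldots,a_N$, the $\chi_a$ in $P^i(\Sigma)$ belong to one composition factor. Put $s=a_0+a_1$. Duality replaces each $a_r$ with $e-a_r$, so we may assume $s\leq e$.

Restrict to the family
\[
f=g+\sum_{r\geq2}c_rx_r^e,\qquad g=\sum_{j=0}^e g_jx_0^jx_1^{e-j},
\]
which contains the torus. The ideal $J_\Sigma$ splits according to the residues of $m_2,\ldots,m_N$ modulo $e$, compatibly with $\CC$ and the $\theta_r$. In the summand of $(a_2,\ldots,a_N)$, the lowest weight is $i$, with basis
\[
y_u=x_0^ux_1^{s-u}x_2^{a_2}\cdots x_N^{a_N},\qquad 0<u<s.
\]
These monomials define a summand $T$ of $V^i_\Sigma$. Since $s<p$, the $(u,v)$ entry of $\Phi_i$ on this summand is, up to a common unit, the coefficient of $x_0^{pu-v}$ in $g(x_0,1)^s$. The characters of $T$ are exactly the $\chi_a$ in question, and $V^i_\Sigma$ is multiplicity-free on the torus. It is therefore enough to prove that $T$ is irreducible. If $s=e$, then Proposition \ref{compare} for binary forms shows that $T$ is a twist of the standard representation of $S_e$, which is irreducible as $p\nmid e$.

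Let $s<e$. Apply Section \ref{construction} to this family, with the linear forms $\ell_j=em_0-j(m_0+m_1)$ for $0<j<e$, and write $t_j=t_{\ell_j}$. The matrix of $T$ becomes polynomial in $t$, and $T$ extends to the locus where this matrix is invertible. Put $\lambda_u=eu/s$, so that consecutive $\lambda_u$ are more than $1$ apart. At $t=0$, the $(u,v)$ entry vanishes unless $\lfloor\lambda_u\rfloor\leq\lambda_v\leq\lceil\lambda_u\rceil$. So the matrix is diagonal there, and its entries are the common unit times
\[
\binom{s}{\mu}g_j^{s-\mu}g_{j+1}^\mu,\qquad j=\lfloor\lambda_u\rfloor,\quad \mu=eu-sj<s .
\]
These are nonzero and have distinct Kummer characters. Hence a proper nonzero subrepresentation $T'\subset T$ is spanned at $t=0$ by some of the lines $y_u$. Choose $u$ such that it contains exactly one of the lines $y_u$ and $y_{u+1}$.

Put $\alpha=\lceil\lambda_u\rceil-1$ and $\beta=\lfloor\lambda_{u+1}\rfloor+1$. The only $\lambda_v$ in the open interval $(\alpha,\beta)$ are $\lambda_u$ and $\lambda_{u+1}$. Impose $t_\alpha=t_\beta=0$, omitting a condition if its index is $0$ or $e$. Then $y_u$ and $y_{u+1}$ span a $\Phi_i$-stable plane, and $T'$ meets it in a stable line. After rescaling by the remaining $t_j$, the matrix of the plane is
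\[
Z=\begin{pmatrix}\kappa_{eu}&\kappa_{eu-1}\\ \kappa_{e(u+1)+1}&\kappa_{e(u+1)}\end{pmatrix},\qquad\text{where}\quad \sum_l\kappa_lx^l=\Bigl(\sum_{j=\alpha}^\beta g_jx^j\Bigr)^s.
\]
The four indices are distinct and lie in $[s\alpha,s\beta]$. As $s<p$, the four entries are nonzero, and no two of them share a monomial.

Regard all variables other than $g_\alpha,\ldots,g_\beta$ as constants, and span the stable line by a vector $(\omega_1,\omega_2)$ of coprime polynomials. Then $Z(\omega_1,\omega_2)^{t}$ is a polynomial multiple of $(\omega_1^p,\omega_2^p)^{t}$, and it is nonzero. If $\delta=\max\deg\omega_l$, this gives $s+\delta\geq p\delta$, so $\delta=0$. Stability now says that
\[
\omega_2^p\bigl(\kappa_{eu}\omega_1+\kappa_{eu-1}\omega_2\bigr)=\omega_1^p\bigl(\kappa_{e(u+1)+1}\omega_1+\kappa_{e(u+1)}\omega_2\bigr).
\]
Since the entries are linearly independent, $\omega_1=\omega_2=0$, a contradiction.
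\end{proof}

\subsection{Dependence on a single coefficient}

We return to the notation of Section \ref{faces}.

\begin{lem}\label{onecoeff}
Let $F$ have size at most $e$, and let $u\in F$ be a lattice point. Then $K_u$ and $\Pi_\CH$ have the same image in the automorphism group of $P^i(F)$. In particular, every nontrivial constituent of $P^i(F)$ involves $u$.
\end{lem}

\begin{proof}
The quotient of the second image by the first defines a Galois cover of the ordinary locus in the projective space of forms supported on $F$. The group of linear substitutions permutes the finitely many Galois covers arising from $\Lambda_{i-1}/p$. It has no nontrivial finite quotients, so it preserves the branch divisor $D$ of ours. The cover is generically independent of $c_u$. Hence the cone over $D$ is invariant under translation by multiples of the corresponding monomial, and so by the subrepresentation that this monomial generates. The space of forms of a given degree less than $p$ is an irreducible representation of the general linear group. Therefore $D$ is empty. By purity of the branch locus and simple connectedness of projective space, the cover is trivial.
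\end{proof}

\begin{lem}\label{nontriv}
If $N\geq1$, $N+1\leq d\leq e$ and $1\leq i\leq N$, then $P^i(\Sigma)$ has a nontrivial constituent.
\end{lem}

\begin{proof}
For $N=1$, a transposition has the eigenvalue $-1$. For $N\geq2$, we may assume by duality that $i\leq N-1$. The simplex $F'=\{m_0=1\}$ has size $d-1\geq N$, so it contains a lattice point $u$ interior to $\Delta$. By induction and Lemma \ref{onecoeff}, some constituent of $P^i(F')$ involves $u$. Now apply Lemma \ref{finer} with $F=\Delta$.
\end{proof}

\section{Irreducibility modulo $p$}\label{irred}

In this section and the next, we assume $n\geq1$, $p\geq n+4$ and $d\geq e$. Thus $e\geq N+2$. We fix $i$ with $1\leq i\leq N$, take $\CL=\CL_0$, and identify each local system with its stalk at $o$, tensored with $k$.

\subsection{Cells}

\begin{defi}
A \emph{cell} is a simplex $\sigma=F(b,\Sigma)$ of size $e$. We write $\Pi_\sigma=\Pi_\CH$ for $\CH=\{m_r-b_rw\mid b_r>0\}$, and $\Pi_{\sigma,\sigma'}$ for the group attached to the union of two such sets. Two cells are \emph{adjacent} if their intersection has size $e-1$. A representation of $\Pi_\sigma$ \emph{carries} $\sigma$ if $P^i(\sigma)$ is one of its constituents.
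\end{defi}

Any two cells are joined by a chain of adjacent ones. For a cell $\sigma=F(b,\Sigma)$, put $B=\{r\mid b_r=0\}$. A face $F(b,I)$ of $\sigma$ meets the interior of $\Delta$ exactly when $B\subseteq I$.

Let $A\supseteq\Sigma\smallsetminus B$. Over the stratum of $\sigma$, the monomials in the ideal $J_A$ of $R_\sigma$ are killed by all monomials outside the cone over $\sigma$. So they also span a stable ideal of $R$, and we obtain $\Pi_\sigma$-equivariant maps
\begin{equation}\label{maps}
V^i_\Sigma(\sigma)\to V^i_{\Sigma\smallsetminus B}(\sigma)\to V^i\to V^i(\sigma).
\end{equation}
We write $J_\sigma\subseteq R$ for the ideal obtained from $A=\Sigma$. It is spanned by the monomials in the open cone over $\sigma$.

\begin{lem}\label{onecell}
Let $u$ be an interior lattice point of a cell $\sigma$.
\begin{enumerate}
\item The representation $P^i(\sigma)$ occurs at most once in $V^i$, and no other constituent for $\Pi_\sigma$ involves $u$.
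\item For $\gamma\in K_u\subseteq\Pi_\sigma$, the rank of $\gamma-1$ on $V^i$ is at most $e^N$.
\end{enumerate}
\end{lem}

\begin{proof}
The sequence $V^i_\Sigma(\sigma)\to V^i\to V^i(R/J_\sigma)\to0$ is exact. Since $X^u\in J_\sigma$, the last term does not depend on $c_u$, so $K_u$ acts trivially on it. The first term has dimension at most $e^N$. It contains $P^i(\sigma)$ once, and its other constituents come from proper faces of $\sigma$. Finally, $P^i(\sigma)$ is irreducible and involves $u$, by Proposition \ref{fermat} and Lemma \ref{onecoeff}.
\end{proof}

\begin{lem}\label{overlap}
Let $F$ be a face of a cell $\sigma$, and let $1\leq i'\leq\dim F$. Let $\sigma'$ be a cell whose interior contains a lattice point of the relative interior of $F$. Let $Q$ be a $\Pi_{\sigma'}$-subquotient of $V^i$ whose constituents for $\Pi_{\sigma,\sigma'}$ include all those of $P^{i'}(F)$. Then $Q$ carries $\sigma'$.
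\end{lem}

\begin{proof}
Let $u$ be the lattice point. The simplex $F'=F\cap\sigma'$ has the same dimension as $F$ and contains $u$ in its relative interior. So its size lies between $\dim F'+1$ and $e$. By Lemmas \ref{nontriv}, \ref{onecoeff} and \ref{finer}, the restriction of $P^{i'}(F)$ to $\Pi_{\sigma,\sigma'}$ has a constituent involving $u$. By Remark \ref{involve}, some constituent of $Q$ for $\Pi_{\sigma'}$ involves $u$. By Lemma \ref{onecell}, it is $P^i(\sigma')$.
\end{proof}

\begin{rmk}\label{exists}
Since $e-1\geq N+1$, the condition on $\sigma'$ holds when $F=\sigma$ and $\sigma'$ is adjacent to $\sigma$. A suitable $\sigma'$ also exists for every face $F=F(b,I)$ with $B\subseteq I$. To obtain it, lower $b_r$ by one for each $r\notin I$, and raise one $b_r$ with $r\in I$ by $N+1-|I|$. Then $F\cap\sigma'$ has size $e-(N+1)+|I|\geq|I|$, and any lattice point in its relative interior will do.
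\end{rmk}

\subsection{Covering the simplex by cells}

Let $\mathbb V^i$ be the image of $V^i_\Sigma\to V^i$.

\begin{lem}\label{cover}
The images of the $V^i_\Sigma(\sigma)$ span $\mathbb V^i$, and the map $V^i\to\bigoplus_\sigma V^i(\sigma)$ is injective.
\end{lem}

\begin{proof}
Both statements concern the fibers at $o$. Let $m\in M$ have positive coordinates, and put $w=w(m)$. The nonnegative integers $\lceil m_r/w\rceil-1$ have sum at least $d-(N+1)\geq d-e$. So there is $b\in\N^\Sigma$ with $\sum_r b_r=d-e$ and $m_r>b_rw$ for all $r$. Hence $J_\Sigma=\sum_\sigma J_\sigma$, which gives the first statement.

The vertices of each maximal simplex of the triangulation are linearly independent modulo $p$, so the $\theta_r$ form a system of parameters of $R_o$. By Theorem \ref{hochster}, $J_\Sigma/\theta J_\Sigma$ is the canonical module of the Artinian ring $R_o/\theta R_o$. In particular, it is faithful. Suppose $\xi\in R_o$ maps to zero in every $R_\sigma/\theta R_\sigma$. The kernel of $R_o\to R_\sigma$ kills $J_\sigma$, so $\xi J_\sigma\subseteq\theta J_\sigma$ for every $\sigma$. Thus $\xi$ kills $J_\Sigma/\theta J_\Sigma$, and $\xi\in\theta R_o$.
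\end{proof}

\begin{prop}\label{glue}
The space $\mathbb V^i$ carries every cell, and it has no proper nonzero subspace stable under all the groups $\Pi_\sigma$.
\end{prop}

\begin{proof}
We first compute the dimension, at the generic form. There the $x_r\,\partial f/\partial x_r$ form a regular sequence. So the annihilator of $x_0\cdots x_N$ modulo their ideal is the Jacobian ideal, and
\begin{equation}\label{dim}
\dim\mathbb V^i=h_{i-1}>0 .
\end{equation}

Let $Q$ be a nonzero subspace or quotient of $\mathbb V^i$, stable under all the $\Pi_\sigma$. We claim that, for some cell $\sigma=F(b,\Sigma)$, it has a constituent $P^{i'}(F(b,I))$ with $B\subseteq I$ and $1\leq i'<|I|$.

Suppose that $Q$ is a subspace. By Lemma \ref{cover}, it has nonzero image in some $V^i(\sigma)$. This image lies in the image of $V^i_B(\sigma)$. So $Q$ has a constituent common to $V^i(\sigma)$ and $V^i_B(\sigma)$. By Propositions \ref{compare} and \ref{fermat}, this constituent comes from a single $I$, and $i=i-|B\smallsetminus I|$. It is nontrivial because $i\geq1$.

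Suppose that $Q$ is a quotient. By Lemma \ref{cover}, some $V^i_\Sigma(\sigma)$ has nonzero image in $Q$. By \eqref{maps}, $Q$ has a constituent common to $V^i_\Sigma(\sigma)$ and $V^i_{\Sigma\smallsetminus B}(\sigma)$. As before, this forces $|\Sigma\smallsetminus I|=|(\Sigma\smallsetminus B)\smallsetminus I|$, that is, $B\subseteq I$. The constituent is nontrivial because $i\leq N$. This proves the claim.

By Lemma \ref{overlap} and Remark \ref{exists}, $Q$ carries some cell. For the same reason it carries the adjacent cells, and hence all cells. If $\mathbb V^i$ had a proper nonzero stable subspace, then both this subspace and the quotient by it would carry $\sigma$. This contradicts Lemma \ref{onecell}.
\end{proof}

\begin{thm}\label{thm-irr}
Let $n\geq1$, $p\geq n+4$ and $d\geq p-1$, with $p\nmid d$. For $0\leq j\leq n$, the local system $\Lambda_j/p$ is absolutely irreducible. More precisely, $P^i(\Sigma)\cong\mathbb V^i$, and this representation involves every interior lattice point of $\Delta$.
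\end{thm}

\begin{proof}
By Proposition \ref{glue}, $\mathbb V^i$ is an irreducible representation of $\Pi_\emptyset$. Every interior lattice point of $\Delta$ is interior to some cell, so $\mathbb V^i$ involves it, by Lemma \ref{onecoeff} and Remark \ref{involve}. By Proposition \ref{compare}, $\mathbb V^i$ is therefore a constituent of $P^i(\Sigma)$. The dimensions agree by \eqref{dim}.
\end{proof}

\section{The monodromy of the Igusa tower}\label{big}

Let $\overline G_i$ be the image of $\Pi_\emptyset$ in $\GL(\mathbb V^i)$. By Theorem \ref{thm-irr}, it is the monodromy group of $(\Lambda_{i-1}/p)^\vee$. Here ``large'' means large in terms of $n$ and $p$. Note that $h_{i-1}\leq d^N$, and that $h_{i-1}\to\infty$ as $d\to\infty$.

\subsection{A large simple section}

\begin{lem}\label{section}
For large $d$, the group $\overline G_i$ has a section $\PSL_g(\F_p)$ with $g\geq d/2-N$.
\end{lem}

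\begin{proof}
We use induction on $N$. By duality, we may assume $i\leq N-1$.

Let $N=2$, so that $\Lambda_0/p$ is the first \'etale cohomology of a plane curve, with coefficients in $\F_p$. The generic pointed curve $C$ of genus $g=\lfloor(d-1)/2\rfloor$ has a birational plane model $Y$ of degree $d$ over its field of definition, and $H^1(Y,\F_p)\to H^1(C,\F_p)$ is surjective. Over the space of all plane curves of degree $d$, the groups $H^1(Y,\F_p)$ are the geometric fibers of a separated \'etale group scheme, namely the fixed points of Frobenius on the bundle $H^1(Y,\CO_Y)$. So every fiber embeds in the generic one, compatibly with a decomposition group. The claim follows from Theorem \ref{ekedahl}.

Let $N\geq3$. Choose $b\in\{1,2\}$ with $p\nmid d-b$, and let $F'=\{m_0=b\}$. By Theorem \ref{thm-irr}, $P^i(F')$ is irreducible and involves a lattice point interior to $\Delta$. By Lemma \ref{finer}, its monodromy group is a section of $\overline G_i$.
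\end{proof}

\begin{lem}\label{wreath}
For large $d$, the group $\overline G_i$ does not permute the summands of a decomposition of $\mathbb V^i$ into subspaces of dimension at most $e^N$. Its quotient by scalars does not embed in a symmetric group of degree $h_{i-1}+2$.
\end{lem}

\begin{proof}
Otherwise, the simple group $H=\PSL_g(\F_p)$ of Lemma \ref{section} is a section either of a symmetric group of degree at most $d^N+2$ or of a finite subgroup of $\GL_b(k)$, where $b=e^N$.

In the first case, take a permutation group that surjects onto $H$, and pass to successive point stabilizers until surjectivity fails. This gives a proper subgroup of $H$ of index at most $d^N+2$. But a nontrivial complex representation of $H$ has dimension at least $p^{g-1}-1$ for large $g$ \cite{LS}.

In the second case, note that a finite $2$-subgroup of $\GL_b(k)$ is monomial, so it is generated by at most $b+\log_2 b!$ elements. But $H$ contains an elementary abelian $2$-group of rank $g-2$. Both cases are impossible for large $d$.
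\end{proof}

\subsection{The main theorem}

\begin{prop}\label{classical}
For large $d$, the group $\overline G_i$ contains $\SL_{h_{i-1}}(\F_p)$ if $2i\neq N+1$, and it contains the group $\Omega$ of the cup product form if $2i=N+1$.
\end{prop}

\begin{proof}
Write $\mathbb V=\mathbb V^i$ and $h=\dim\mathbb V$. For each cell $\sigma$, choose an interior lattice point $u$ and write $K_\sigma$ for the normal subgroup $K_u$ of $\Pi_\sigma$. By Lemmas \ref{onecoeff} and \ref{onecell} and Proposition \ref{glue}, it has the following two properties. It has exactly one nontrivial constituent on $\mathbb V$, namely $P^i(\sigma)$, with multiplicity one. Each of its elements $\gamma$ satisfies $\operatorname{rank}(\gamma-1)\leq e^N$.

We show that $\overline G_i$ is primitive. Suppose it permutes the summands of a decomposition of $\mathbb V$. It does so transitively, and the summands have dimension greater than $e^N$ by Lemma \ref{wreath}. Hence $K_\sigma$ preserves each summand. Let $\mathbb V(\sigma)$ be the unique summand on which $K_\sigma$ has a nontrivial constituent. It is stable under $\Pi_\sigma$ and carries $\sigma$, while the sum of the other summands does not carry $\sigma$. Let $\sigma'$ be adjacent to $\sigma$. If $\mathbb V(\sigma)\neq\mathbb V(\sigma')$, then Lemma \ref{overlap} shows that the sum of the summands other than $\mathbb V(\sigma')$ carries $\sigma'$, which is false. So $\mathbb V(\sigma)$ is independent of $\sigma$, and it equals $\mathbb V$ by Proposition \ref{glue}.

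We show that $\overline G_i$ is tensor-indecomposable. Suppose it preserves both factors of $\mathbb V=V_1\otimes V_2$, with $2\leq\dim V_1\leq\dim V_2$. Write $\gamma\in K_\sigma$ as $\gamma_1\otimes\gamma_2$. If $v$ and $\gamma_1v$ are independent for some $v$, then $\gamma-1$ is injective on $v\otimes V_2$, so its rank is at least $\sqrt h>e^N$. Thus $K_\sigma$ acts on $V_1$ by scalars, and all its constituents on $\mathbb V$ have multiplicity at least two. This is a contradiction.

Theorem \ref{gs} now applies, and Lemma \ref{wreath} excludes the alternating and symmetric groups. So $\overline G_i$ has a normal classical subgroup $H$ with natural module $\mathbb V$. As all traces lie in $\F_p$, the group $H$ is special linear, symplectic or orthogonal over $\F_p$. If $2i=N+1$, then $H$ preserves the symmetric cup product form, so it is the group $\Omega$ of that form.

Let $2i\neq N+1$, and suppose that $H$ is not special linear. Then $\overline G_i$ preserves a nondegenerate bilinear form up to scalars. Each element of $K_\sigma$ fixes a subspace of dimension greater than $h/2$, and so preserves the form exactly. The unique nontrivial constituent $P^i(\sigma)$ is then self-dual for $K_\sigma$. By Lemma \ref{onecoeff} it is self-dual for $\Pi_\sigma$, which contradicts Proposition \ref{fermat}.
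\end{proof}

\begin{thm}\label{thm-main}
Let $n\geq1$ and $p\geq n+4$. For all sufficiently large $d$ prime to $p$, we have $G\supseteq L^+$. Equivalently, the connected components of $\Ig$ are the inverse images of those of the abelian cover $\Ig/L^+$.
\end{thm}

\begin{proof}
The closed commutator subgroup $G'$ of $G$ lies in $L^+$. The reduction of $L^+$ modulo $p$ is a product of quasisimple groups, and $G'$ surjects onto each factor by Proposition \ref{classical}. The Hilbert function of the Jacobian ring is strictly increasing up to its middle, so the ranks $h_j$ with $j\leq n/2$ are distinct. The simple quotients of the factors are therefore pairwise non-isomorphic, and $G'$ surjects onto their product. Since the reduction of $L^+$ is a perfect central extension of this product, $G'$ surjects onto it as well.

Let $\mathbf H=\prod_{j<n/2}\SL(\Lambda_j)\times\mathrm{Spin}(\Lambda_{n/2})$. The inverse image of $G'$ in $\mathbf H(\Z_p)$ surjects onto $\mathbf H(\F_p)$. By Theorem \ref{vasiu}, it is all of $\mathbf H(\Z_p)$, so $G'=L^+$.
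\end{proof}

\subsection{Applications to zeta functions}

\begin{cor}\label{cor-app}
Fix $n$, $p$ and $d$ as in Theorem \ref{thm-main}, and let $q\to\infty$ through the powers of $p$.
\begin{enumerate}
\item For a proportion of the hypersurfaces in $\CU(\F_q)$ that is bounded away from zero, every slope factor of the characteristic polynomial of Frobenius of slope $j\neq n/2$ is irreducible over $\Q_p$.
\item The average over $\CU(\F_q)$ of the number of vectors in $\Lambda_j/p$ fixed by Frobenius tends to $2$ if $j\neq n/2$, and to $p+1$ if $j=n/2$.
\end{enumerate}
\end{cor}

\begin{proof}
By the Chebotarev theorem, the Frobenius classes become equidistributed in a coset of the reduction of $G$ inside the reduction of $L$. This coset is a union of cosets of the reduction of $L^+$.

For (1), every element of $\F_p^\times$ is the norm of a generator of the field $\F_{p^h}$ when $h$ is large. So every coset of $\SL_h(\F_p)$ contains an element with irreducible characteristic polynomial. The slopes above $n/2$ follow by duality.

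For (2), the average over a coset is the number of orbits of $L^+$ on $\Lambda_j/p$ that the coset preserves. A special linear group has two orbits. The group $\Omega$ has $p+1$ orbits: the zero vector, and the nonzero vectors of each norm. All of these are preserved by $L$.
\end{proof}

\begin{rmk}
For $n=2$, the stalk of $\Lambda_1$ at a surface $Y$ is the primitive part of the flat cohomology $H^2(Y_k,\Z_p(1))$. Part (2) then says that $H^2(Y,\mu_p)$, which is an extension of $\mathrm{Br}(Y)[p]$ by $\mathrm{Pic}(Y)/p$, has average order tending to $p(p+1)$ over the ordinary surfaces of degree $d$ in $\mathbb P^3_{\F_q}$.
\end{rmk}

\begin{thebibliography}{Ka79}

\bibitem[AP08]{AP} J.\ Achter and R.\ Pries, \emph{Monodromy of the $p$-rank strata of the moduli space of curves}, Int. Math. Res. Not. (2008), arXiv:0707.2110.

\bibitem[AS89]{AS} A.\ Adolphson and S.\ Sperber, \emph{Exponential sums and Newton polyhedra: cohomology and estimates}, Ann. of Math. \textbf{130} (1989), 367--406.

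\bibitem[Ba93]{Ba} V.\ Batyrev, \emph{Variations of the mixed Hodge structure of affine hypersurfaces in algebraic tori}, Duke Math. J. \textbf{69} (1993), 349--409.

\bibitem[Be86]{Be} A.\ Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. 1194, Springer, 1986, 8--18.

\bibitem[BH98]{BH} W.\ Bruns and J.\ Herzog, \emph{Cohen--Macaulay rings}, revised ed., Cambridge University Press, 1998.

\bibitem[BV23]{BV} F.\ Beukers and M.\ Vlasenko, \emph{Dwork crystals III: from excellent Frobenius lifts towards supercongruences}, Int. Math. Res. Not. (2023).

\bibitem[DA23]{DA} M.\ D'Addezio, \emph{Parabolicity conjecture of $F$-isocrystals}, Ann. of Math. \textbf{198} (2023), arXiv:2012.12879.

\bibitem[De80]{De} P.\ Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem[Dw60]{Dw} B.\ Dwork, \emph{On the rationality of the zeta function of an algebraic variety}, Amer. J. Math. \textbf{82} (1960), 631--648.

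\bibitem[Ek91]{Ek} T.\ Ekedahl, \emph{The action of monodromy on torsion points of Jacobians}, Arithmetic algebraic geometry (Texel, 1989), Progr. Math. 89, Birkh\"auser, 1991, 41--49.

\bibitem[FC90]{FC} G.\ Faltings and C.-L.\ Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[GS03]{GS} R.\ Guralnick and J.\ Saxl, \emph{Generation of finite almost simple groups by conjugates}, J. Algebra \textbf{268} (2003), 519--571.

\bibitem[Hi09]{Hi} H.\ Hida, \emph{Irreducibility of the Igusa tower}, Acta Math. Sin. \textbf{25} (2009), 1--20.

\bibitem[Ig68]{Ig} J.\ Igusa, \emph{On the algebraic theory of elliptic modular functions}, J. Math. Soc. Japan \textbf{20} (1968), 96--106.

\bibitem[Il90]{Il} L.\ Illusie, \emph{Ordinarit\'e des intersections compl\`etes g\'en\'erales}, The Grothendieck Festschrift II, Progr. Math. 87, Birkh\"auser, 1990.

\bibitem[Ka73]{Ka1} N.\ Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. 350, Springer, 1973, 69--190.

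\bibitem[Ka79]{Ka2} N.\ Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque \textbf{63} (1979), 113--164.

\bibitem[LS74]{LS} V.\ Landazuri and G.\ Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra \textbf{32} (1974), 418--443.

\bibitem[OV07]{OV} A.\ Ogus and V.\ Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES \textbf{106} (2007), 1--138.

\bibitem[St92]{St} R.\ Stanley, \emph{Subdivisions and local $h$-vectors}, J. Amer. Math. Soc. \textbf{5} (1992), 805--851.

\bibitem[Ti07]{Ti} Y.\ Tian, \emph{$p$-adic monodromy of the universal deformation of a HW-cyclic Barsotti--Tate group}, arXiv:0708.2022.

\bibitem[Va03]{Va} A.\ Vasiu, \emph{Surjectivity criteria for $p$-adic representations. Part I}, Manuscripta Math. \textbf{112} (2003), 325--355.

\bibitem[Wa93]{Wa} D.\ Wan, \emph{Newton polygons of zeta functions and $L$ functions}, Ann. of Math. \textbf{137} (1993), 249--293.

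\end{thebibliography}

\end{document}
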